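\documentclass[12pt,oneside,reqno]{amsart}

\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{mathtools,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title[Higher Fano varieties without rational points]{Higher Fano varieties without rational points in positive characteristic}
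\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Tsen--Lang problem for the higher Fano varieties of de Jong and Starr.
Let $K$ be a global function field, or the function field of a surface over an algebraically closed field of positive characteristic.
We construct smooth Fano varieties over $K$ of Picard number one which have positive second Chern character, vanishing elementary obstruction, and no rational point.
Thus the expected extension of the Tsen--Lang theorem to $2$-Fano varieties fails in every positive characteristic.
The construction extends to $r$-Fano varieties for every even $r$.
It also gives smooth Fano varieties whose second Chern class is negative.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The theorem of Tsen and Lang produces rational points on hypersurfaces of small degree.
Call $K$ a \emph{function field of dimension $r$} if it is finitely generated of transcendence degree $r$ over an algebraically closed field, or of transcendence degree $r-1$ over a finite field.
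For a hypersurface $X\subset\PP^N_K$ of degree $e$, the theorem states that
\[
N+1>e^r\quad\Longrightarrow\quad X(K)\neq\emptyset;
\]
see \cite{Lang,Nagata}.
If $X$ is smooth with hyperplane class $h$, then
\[
\ch_j(T_X)=\frac{N+1-e^j}{j!}\,h^j\qquad(j\geq1).
\]
The hypothesis is therefore a positivity condition on Chern characters.
This leads to \emph{higher Fano varieties}, introduced by de Jong and Starr for $r=2$ \cite{dJS06,dJS07} and studied in general in \cite{AC12,ABC}.

\begin{definition}\label{def:higher-fano}
A smooth projective geometrically integral variety $X$ over a field $K$ is \emph{$r$-Fano} if $-K_X$ is ample and
\[
\ch_j(T_X)\cdot V>0
\]
for every $2\leq j\leq r$ and every $j$-dimensional subvariety $V\subset X_{\overline K}$.
\end{definition}

The Tsen--Lang problem asks whether this intrinsic condition can replace the bound on the degree.
The following results are known.
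\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=4pt]
\item Let $r=1$.
Smooth Fano varieties have rational points over finite fields \cite{Esnault}, and over function fields of complex curves \cite{GHS}.
Over function fields of curves over algebraically closed fields of positive characteristic, the same holds for separably rationally connected varieties \cite{dJS03}.
\item Let $r=2$.
Severi--Brauer varieties show that one must assume that the elementary obstruction, also called the Brauer obstruction, vanishes.
Under hypotheses of rational simple connectedness, de Jong, He, and Starr then produce rational points over function fields of complex surfaces \cite{dJHS}.
Starr and Xu do so over global function fields, for varieties that deform to rationally simply connected varieties in characteristic zero \cite{SX}.
\end{enumerate}

Rational simple connectedness is hard to verify, and the $2$-Fano condition was proposed as its numerical counterpart.
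The resulting question is whether every $2$-Fano variety with vanishing elementary obstruction over a function field of dimension two has a rational point; see the introductions of \cite{AC13,ABC}.
It is usually posed over the complex numbers.
However, the Tsen--Lang theorem holds in all characteristics, and the case of global function fields arises only in positive characteristic.
We show that the answer is negative over every function field of dimension two and positive characteristic.

\begin{theorem}\label{thm:main}
Let $r\geq2$ be even, let $K$ be a function field of dimension $r$ and characteristic $p>0$, and let $\ell\neq p$ be a prime.
For every integer $n\geq2^r(6p^3\ell)^{r(r-1)}$, there is an $r$-Fano variety $X$ of dimension $n$ over $K$ with the following properties:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item modulo torsion, $\Pic(X_{\overline K})$ is generated by an ample line bundle $L$ defined over $K$;
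\item the elementary obstruction of $X$ vanishes;
\item every closed point of $X$ has degree divisible by $\ell$.
\end{enumerate}
In particular, $X(K)=\emptyset$.
\end{theorem}

The proof rests on a sign.
Dividing a variety by a regular $p$-closed foliation $\OO(-d)\subset T$ does not change its topological space, but it adds
\[
(-1)^j\,\frac{(p^j-1)\,d^j}{j!}\,h^j
\]
to its $j$-th Chern character.
We show that a suitable foliation of $\PP^N$ has many invariant hypersurfaces with smooth quotient, already in degree $e$ close to $(p-1)d$.
For even $j$, the gain $(p^j-1)d^j$ then exceeds the loss $e^j$.
The quotient can thus be $r$-Fano while the hypersurface lies far outside the Tsen--Lang range.

One may ask whether a stronger lower bound on $\ch_2$ restores the conclusion.
In characteristic zero there is little room for such a bound.
Indeed, a smooth complex Fano $n$-fold satisfies
\[
c_2\cdot c_1^{n-2}\geq0,
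\qquad\text{that is,}\qquad
\ch_2\cdot c_1^{n-2}\leq\tfrac12c_1^n;
\]
see \cite{Miyaoka,Ou}.
In positive characteristic this inequality fails, and no constant suffices.

\begin{theorem}\label{thm:chern}
Let $K$ be a function field of dimension two and characteristic $p>0$, and let $\ell\neq p$ be a prime.
For every real number $\lambda$, there is a $2$-Fano variety $X$ over $K$ which satisfies \textup{(i)--(iii)} of Theorem~\ref{thm:main} and for which
\[
\ch_2(T_X)=\mu\,c_1(T_X)^2
\qquad\text{with }\mu>\lambda.
\]
In particular, in each positive characteristic the ratio $c_2c_1^{n-2}/c_1^n$ is unbounded below on smooth Fano varieties of Picard number one.
\end{theorem}

In characteristic two there is an example of dimension $16$; see Remark~\ref{rem:sixteen}.
Our method does not settle the problem in characteristic zero, for odd $r$, or under the additional hypothesis of separable rational connectedness.
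We explain why in Remark~\ref{rem:limits}.

\subsection*{Relation to earlier work}
The closest earlier construction is the Fano fourfold with $H^1(\OO)\neq0$ found by Waldron and Witaszek in characteristic two \cite{WW}.
It is the quotient of a singular complete intersection by the vector field $\sum x_i^2\,\partial/\partial x_i$.
The idea of obtaining a smooth Fano variety from an invariant subvariety that avoids the zeros of such a vector field is theirs.
A vector field of the same kind was used by Hirokado \cite{Hirokado}, and the exact sequence \eqref{eq:four-term} is a case of a result of Ekedahl \cite{Ekedahl}.
The forms in Section~\ref{sec:proof-main} are built like the normic forms of \cite{Lang}.
What we add is the degree bound of Lemma~\ref{lem:jets}, and its combination with the sign above.

\section{Preliminaries and notation}\label{sec:preliminaries}

\subsection{}
From now on, all fields have characteristic $p>0$, and $\ell$ is a prime different from $p$.
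For a field $K$, we fix separable and algebraic closures $K_s\subset\overline K$ and put $\Gamma_K=\operatorname{Gal}(K_s/K)$.
A subscript $K$ on a scheme denotes base change to $K$.

\subsection{}
Identities between Chern classes are understood in the Chow ring with rational coefficients.
Suppose that $h$ is an ample class on $X$, that $\dim X\geq r$, and that $\ch_j(T_X)=a_jh^j/j!$ for $1\leq j\leq r$.
Then $X$ is $r$-Fano if and only if $a_1,\ldots,a_r$ are positive.

\subsection{}
Let $X$ be a smooth geometrically integral variety over $K$.
Following \cite[Section~2.2]{CTS}, we say that its \emph{elementary obstruction vanishes} if the inclusion
\[
K_s^\times\hookrightarrow K_s(X)^\times
\]
has a $\Gamma_K$-equivariant retraction.
This holds whenever $X(K)\neq\emptyset$, and it implies that $\Br(K)\to\Br(K(X))$ is injective.

\subsection{}\label{ss:slice}
Let $\partial$ be a derivation of an $\FF_p$-algebra $B$ with $\partial^p=0$, and let $A=\ker\partial$.
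If $\partial y=1$ for some $y\in B$, then
\[
B=A\oplus Ay\oplus\cdots\oplus Ay^{p-1}.
\]
Indeed, if $\partial^{i+1}\varphi=0$ with $i<p$, then $\partial^i\varphi\in A$, and $\varphi-(y^i/i!)\,\partial^i\varphi$ is killed by $\partial^i$.
By induction, $1,y,\ldots,y^{p-1}$ span $B$.
Applying powers of $\partial$ to a linear relation shows that they are independent.

\subsection{}\label{ss:interpolation}
Let $W\subset\PP^N$ be a finite subscheme of length $c$ over an algebraically closed field.
Then
\[
H^0(\PP^N,\OO(m))\longrightarrow H^0(W,\OO_W(m))
\]
is surjective for $m\geq c-1$.
To see this, choose an affine chart containing $W$.
The images in $H^0(W,\OO_W)$ of the polynomials of degree at most $m$ increase strictly with $m$ until they fill the whole algebra.

\subsection{}\label{ss:factorial}
We use two facts about factorial rings.
A noetherian local complete intersection ring is factorial if its localizations at primes of height at most three are factorial \cite[Expos\'e~XI, Corollaire~3.14]{SGA2}.
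A finitely generated normal graded domain $C=\bigoplus_{m\geq0}C_m$, with $C_0$ a field, has the same divisor class group as its localization at the irrelevant ideal \cite[Section~10]{Fossum}.

\section{Examples of higher Fano varieties}\label{sec:examples}

\subsection{}
Fix an integer $N\geq5$ and a power $q>1$ of $p$, and put $d=q-1$.
On $S=\FF_p[x_0,\ldots,x_N]$, consider the derivation
\[
D=\sum_{i=0}^N x_i^q\frac{\partial}{\partial x_i}.
\]
It is homogeneous of degree $d$.
Since $D^p$ is a derivation and $D^2x_i=0$ for all $i$, we have $D^p=0$.

The graded ring $R=\ker D$ contains all $p$-th powers.
Hence it is finitely generated, and
\[
\pi:\PP^N\longrightarrow\overline Z:=\Proj R
\]
is a finite universal homeomorphism.
The ring $R$ also contains the forms
\[
m_{ij}=x_i^qx_j-x_ix_j^q.
\]
Their common zero locus $\Sigma\subset\PP^N$ is finite, with geometric points $\PP^N(\FF_q)$.
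Set
\[
U=\PP^N\setminus\Sigma,\qquad
Z=\overline Z\setminus\pi(\Sigma),\qquad
L=\OO_{\overline Z}(1)|_Z.
\]

\begin{proposition}\label{prop:quotient}
The scheme $Z$ is smooth of dimension $N$ over $\FF_p$.
Moreover, the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The morphism $\pi:U\to Z$ is finite and flat of degree $p$.
The sheaf $L$ is invertible, $\pi^*L\cong\OO_U(1)$, and $L^m\cong\OO_{\overline Z}(m)|_Z$ for all $m$.
\item There is a homomorphism $\beta:L^{pd}\to\Omega_Z$ which fits into an exact sequence of vector bundles
\begin{equation}\label{eq:four-term}
0\longrightarrow\OO_U(pd)\xrightarrow{\ \pi^*\beta\ }\pi^*\Omega_Z
\longrightarrow\Omega_U\longrightarrow\OO_U(d)\longrightarrow0.
\end{equation}
\item For every $m$, the operator $D^{p-1}$ induces a surjection of $\OO_Z$-modules
\[
\pi_*\OO_U(m)\longrightarrow L^{m+(p-1)d}.
\]
\end{enumerate}
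\end{proposition}

\begin{proof}
Fix $i\neq j$, and let $A\subset B$ be the degree-zero parts of
\[
R[1/m_{ij}]\subset S[1/m_{ij}].
\]
The schemes $\Spec A$ cover $Z$, and $\pi^{-1}(\Spec A)=\Spec B$.
Since $x_i$ divides $m_{ij}$, it is a unit in $S[1/m_{ij}]$.
Put
\[
u=m_{ij}/x_i^q,\qquad v=x_i^{-d}.
\]
Then $u$ is a unit of degree one with $Du=0$, and $Dv=-d=1$.
Thus
\[
R[1/m_{ij}]=A[u^{\pm1}],\qquad S[1/m_{ij}]=B[u^{\pm1}],
\]
which gives the assertions about $L$.

The derivation $\partial=u^{-d}D$ of $B$ has kernel $A$ and satisfies $\partial^p=0$.
For $y=u^dv\in B$ we have $\partial y=1$.
By \S\ref{ss:slice},
\[
B\cong A[Y]/(Y^p-b),\qquad b=y^p\in A.
\]
This proves (i).
As $B$ is regular and faithfully flat over $A$, the ring $A$ is regular, and hence smooth over $\FF_p$.

The presentation of $B$ gives
\[
\Omega_B\cong\bigl((B\otimes_A\Omega_A)/B\,\mathrm db\bigr)\oplus B\,\mathrm dy.
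\]
Both $\Omega_A$ and $\Omega_B$ are locally free of rank $N$, so $\mathrm db\in\Omega_A$ vanishes nowhere.
The globally defined map $\Omega_U\to\OO_U(d)$, $\mathrm d\varphi\mapsto D\varphi$, kills the first summand and sends $\mathrm dy$ to the generator $u^d$.
It remains to glue the forms $\mathrm db$.
Denote the data on a second chart by primes.
On the overlap we have $D(v'-v)=0$, so
\[
y'=c^dy+a,\qquad c=u'/u,\quad a=(u')^d(v'-v),
\]
where $c$ and $a$ are regular functions on the overlap in $Z$.
Therefore $b'=c^{pd}b+a^p$ and $\mathrm db'=c^{pd}\,\mathrm db$.
The assignments $u^{pd}\mapsto\mathrm db$ thus glue to a map $\beta$, and (ii) follows.

Finally, $D^{p-1}$ is $R$-linear and takes values in $R$.
On each chart,
\[
D^{p-1}(u^my^{p-1})=(p-1)!\,u^{m+(p-1)d}
\]
generates $L^{m+(p-1)d}$.
This proves (iii).
\end{proof}

\subsection{}
Let $K$ be any field.
The conclusions of Proposition~\ref{prop:quotient} are preserved by base change to $K$, and $R_e\otimes K$ is the space of forms of degree $e$ over $K$ killed by $D$.
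The next lemma shows that such forms are plentiful in degrees below $pd$, once $d$ is large.

\begin{lemma}\label{lem:jets}
Suppose that $e\geq(p-1)d+2p-1$.
For every closed point $z\in Z_{\overline K}$, the evaluation map
\[
R_e\otimes\overline K\longrightarrow L^e\otimes\OO_z/\mathfrak m_z^2
\]
is surjective.
\end{lemma}

\begin{proof}
It suffices to show that $R_e\otimes\overline K$ surjects onto $L^e|_\tau$ for every subscheme $\tau$ of length two supported at $z$.
Put $m=e-(p-1)d$.
The subscheme $W=\pi^{-1}(\tau)$ has length $2p$, and $m\geq2p-1$.
By \S\ref{ss:interpolation} and Proposition~\ref{prop:quotient}(iii), both maps in
\[
S_m\otimes\overline K\longrightarrow H^0(W,\OO_W(m))
=\bigl(\pi_*\OO_U(m)\bigr)|_\tau\xrightarrow{\ D^{p-1}\ }L^e|_\tau
\]
are surjective.
Their composite factors through $D^{p-1}:S_m\otimes\overline K\to R_e\otimes\overline K$.
\end{proof}

For a nonzero $f\in R_e\otimes K$, let
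\[
X_f\subset\overline Z_K,\qquad H_f=\pi^{-1}(X_f)\subset\PP^N_K
\]
be the closed subschemes that it defines.
We call $f$ \emph{admissible} if $H_f$ is disjoint from $\Sigma_K$, the scheme $X_f$ is smooth over $K$, and $H_f$ is smooth over $K$ outside a finite set.

\begin{lemma}\label{lem:bertini}
Suppose that $p\mid e$ and $e\geq(p-1)d+2p-1$.
Then the admissible forms contain a nonempty Zariski open subset of $R_e\otimes\overline K$.
\end{lemma}

\begin{proof}
We work over $\overline K$.
Since $x_i^e\in R_e$ for all $i$, a general $f$ vanishes at no point of $\Sigma$.
Let $\delta=\dim R_e$, and consider the closed subsets
\[
\begin{aligned}
I_1&=\{(z,f):f(z)=0,\ \mathrm df(z)=0\},\\
I_2&=\{(z,f):f(z)=0,\ \mathrm df(z)\in\operatorname{im}\beta(z)\}
\end{aligned}
\]
of $Z\times\mathbb A^\delta$.
Here $\mathrm df(z)$ is computed on $Z$, in a local trivialization of $L^e$.
By Lemma~\ref{lem:jets}, their fibers over a point of $Z$ are linear subspaces of codimension $N+1$ and $N$, respectively.
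Hence $\dim I_1\leq\delta-1$ and $\dim I_2\leq\delta$.
For general $f$, the fiber of $I_1$ over $f$ is therefore empty and that of $I_2$ is finite.
The former is the singular locus of $X_f$.
By \eqref{eq:four-term}, the latter is the image of the singular locus of $H_f$.
\end{proof}

\subsection{}
We now compute the invariants of these varieties.

\begin{theorem}\label{thm:invariants}
Let $f\in R_e\otimes K$ be admissible, with $e>0$.
Then $X=X_f$ is a smooth projective geometrically integral variety of dimension $n=N-1$, and $L|_X$ is ample.
Write $h=c_1(L|_X)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The bundle $L|_X$ generates $\Pic(X_{\overline K})$ modulo torsion.
\item The elementary obstruction of $X$ vanishes.
\item For $j\geq1$, we have $\ch_j(T_X)=a_jh^j/j!$, where
\begin{equation}\label{eq:aj}
a_j=n+2+(-1)^j(p^j-1)d^j-e^j.
\end{equation}
\end{enumerate}
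\end{theorem}

\begin{proof}
Put $H=H_f$.
The scheme $X$ is projective, and it is a Cartier divisor in $Z_K$ with normal bundle $L^e|_X$.
The morphism $\pi:H\to X$ is finite and flat of degree $p$.
Since $H$ is geometrically connected and $X$ is smooth, $X$ is geometrically integral.
Since $\pi^*(L|_X)\cong\OO_H(1)$, the bundle $L|_X$ is ample.

Let $K'$ be either $K_s$ or $\overline K$, and set
\[
C=K'[x_0,\ldots,x_N]/(f).
\]
This is a hypersurface ring of dimension $N\geq5$ whose singular locus has dimension at most one.
It is thus regular in codimension at most three.
In particular, it is a normal graded domain, and it is factorial by \S\ref{ss:factorial}.
Its units are the nonzero constants.

Take $K'=\overline K$.
Factoriality shows that $\Pic(H_{\overline K})$ is generated by $\OO_H(1)$.
If $M$ is a line bundle on $X_{\overline K}$, then $\pi^*M\cong\pi^*L^a$ for some integer $a$.
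Taking norms gives $M^p\cong L^{pa}$, which proves (i).

Now take $K'=K_s$, and let $Q$ be the fraction field of $C$.
We have an exact sequence of discrete $\Gamma_K$-modules
\[
1\longrightarrow K_s^\times\longrightarrow Q^\times
\longrightarrow\bigoplus_{\mathfrak p}\ZZ\,\mathfrak p\longrightarrow0,
\]
where $\mathfrak p$ runs over the primes of height one in $C$.
By Hilbert's Theorem~90, each $\mathfrak p$ has a generator fixed by the stabilizer of $\mathfrak p$.
Choose such a generator for one prime in each orbit, and use its conjugates for the other primes.
This splits the sequence equivariantly, so there is an equivariant retraction $Q^\times\to K_s^\times$.
Its restriction along $K_s(X)\subset K_s(H)\subset Q$ proves (ii).

For (iii), combine the dual of \eqref{eq:four-term} with the Euler sequence of $\PP^N$ and the normal sequence of $X\subset Z_K$.
In the Grothendieck group of vector bundles on $H$, we obtain
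\[
[\pi^*T_X]=(N+1)[\OO(1)]-[\OO]-[\OO(-d)]+[\OO(-pd)]-[\OO(e)].
\]
Consequently,
\[
\ch_j(\pi^*T_X)\cap[H]=\frac{a_j}{j!}\,c_1(\pi^*L)^j\cap[H].
\]
The result follows by pushing forward to $X$, since $\pi_*[H]=p[X]$.
\end{proof}

\begin{corollary}\label{cor:positivity}
In the situation of Theorem~\ref{thm:invariants}, suppose that $e\leq(p-\tfrac12)d$.
Then
\[
a_j>\tfrac34d^j\quad\text{for even }j\geq2,
\qquad
a_j>n+2-2(pd)^j\quad\text{for odd }j.
\]
In particular, if $r\geq2$ is even, $n\geq r$, and $n+2\geq2(pd)^{r-1}$, then $X$ is $r$-Fano.
\end{corollary}

\begin{proof}
The bound for odd $j$ is immediate from \eqref{eq:aj}.
The sequence $p^j-(p-\frac12)^j$ increases with $j$, so for $j\geq2$ we have
\[
p^j-1-\bigl(p-\tfrac12\bigr)^j\geq p^2-1-\bigl(p-\tfrac12\bigr)^2=p-\tfrac54\geq\tfrac34.
\]
This gives the bound for even $j$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof-main}

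\subsection{}
We say that a form over a field is \emph{$\ell$-anisotropic} if it has no nontrivial zero over any finite extension of degree prime to $\ell$.
Inseparable extensions are allowed here.

\begin{lemma}\label{lem:perturb}
Let $\mathfrak o$ be a discrete valuation ring with fraction field $K$, uniformizer $t$, and residue field $\kappa$.
Let $s$ be a power of $\ell$, and let $g_0$ be a form over $\mathfrak o$ of degree $s$ in $m$ variables whose reduction is $\ell$-anisotropic over $\kappa$.
Let $g$ be obtained from the form
\[
\sum_{i=0}^{s-1}t^i\,g_0(x_{i1},\ldots,x_{im})
\]
by setting a proper subset of its $sm$ variables, possibly empty, equal to zero.
Let $e$ be a positive multiple of $s$, and let $f_1$ be any form over $\mathfrak o$ of degree $e$ in the remaining variables.
Then
\[
f=g^{e/s}+t^ef_1
\]
is $\ell$-anisotropic over $K$.
\end{lemma}

\begin{proof}
Let $E/K$ be a finite extension of degree prime to $\ell$, and let $\widehat K$ be the completion of $K$.
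The finite $\widehat K$-algebra $E\otimes_K\widehat K$ has a residue field $E'$ of degree prime to $\ell$, and $E$ embeds in $E'$.
Let $w$ be the valuation of $E'$ normalized by $w(t)=1$, with value group $\frac1\epsilon\ZZ$.
Since $\widehat K$ is complete, $[E':\widehat K]$ is the product of $\epsilon$ and the residue degree.
Both are therefore prime to $\ell$.

For a vector over $E'$, let $w$ denote the least valuation of its coordinates.
The hypothesis on $g_0$ gives
\[
w(g_0(\xi))=s\,w(\xi)\qquad\text{for every nonzero }\xi\in(E')^m.
\]
Let $x$ be a nonzero vector of values of the remaining variables, scaled so that $w(x)=0$.
Extend it by zeros, and let $\xi_0,\ldots,\xi_{s-1}$ be the resulting blocks.
The nonzero terms of $g(x)=\sum t^ig_0(\xi_i)$ have valuations $i+s\,w(\xi_i)$.
These are pairwise distinct: equality for $i$ and $i'$ gives $s\mid\epsilon(i-i')$, and hence $i=i'$.
Some block has $w(\xi_i)=0$, so $w(g(x))\leq s-1$.
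Thus
\[
w\bigl(g(x)^{e/s}\bigr)<e\leq w\bigl(t^ef_1(x)\bigr),
\]
and $f(x)\neq0$.
\end{proof}

\subsection{}\label{ss:forms}
Let $K$ be a function field of dimension $r$ which is neither finite nor algebraically closed.
A prime divisor on a normal model gives a discrete valuation of $K$ whose residue field is a function field of dimension $r-1$.

It follows that, for every power $s$ of $\ell$, every function field of dimension $r\geq0$ carries an $\ell$-anisotropic form of degree $s$ in $s^r$ variables.
Over an algebraically closed field, take $x^s$.
Over a finite field, take the norm form of the extension of degree $s$; this extension remains a field after any base change of degree prime to $\ell$.
In all other cases, argue by induction, using Lemma~\ref{lem:perturb} with $e=s$ and $f_1=0$.

\begin{proposition}\label{prop:pointless}
Let $K$ be a function field of dimension $r\geq2$.
Let $q>1$ be a power of $p$, let $d=q-1$, and let $s$ be a power of $\ell$.
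Suppose that $n$ and $e$ are integers satisfying
\[
6\leq n+2\leq s^r,\qquad ps\mid e,\qquad e\geq(p-1)d+2p-1.
\]
Then there is a smooth projective geometrically integral variety $X$ of dimension $n$ over $K$ which satisfies \textup{(i)--(iii)} of Theorem~\ref{thm:main}, and whose Chern characters are given by \eqref{eq:aj}.
\end{proposition}

\begin{proof}
We use the construction of Section~\ref{sec:examples} with $N=n+1$.
Choose a discrete valuation ring $\mathfrak o$ of $K$ as above.
Its residue field carries an $\ell$-anisotropic form of degree $s$ in $s^{r-1}$ variables; let $g_0$ be a lift to $\mathfrak o$.
As $N+1\leq s^r$, we may take the form $g$ of Lemma~\ref{lem:perturb} to have exactly $N+1$ variables.

Since $p$ divides $e/s$, the form $g^{e/s}$ is killed by $D$.
The ring $\mathfrak o$ is infinite, so the set
\[
g^{e/s}+t^e(R_e\otimes\mathfrak o)
\]
is Zariski dense in $R_e\otimes\overline K$.
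By Lemma~\ref{lem:bertini}, it contains an admissible form $f$, which is $\ell$-anisotropic by Lemma~\ref{lem:perturb}.
Set $X=X_f$.

In view of Theorem~\ref{thm:invariants}, only the assertion about closed points remains.
Suppose that $x\in X$ is a closed point of degree prime to $\ell$.
The fiber of $H_f\to X$ over $x$ is a finite $K$-scheme of degree $p\deg(x)$, which is prime to $\ell$.
It therefore contains a point of degree prime to $\ell$.
This contradicts the fact that $f$ is $\ell$-anisotropic.
\end{proof}

\subsection{}\label{ss:degree}
Suppose that $d\geq6ps$, and let $e$ be the least multiple of $ps$ with $e\geq(p-1)d+2p-1$.
Then
\[
e<(p-1)d+3ps\leq\bigl(p-\tfrac12\bigr)d.
\]
This choice of $e$ meets the requirements of both Proposition~\ref{prop:pointless} and Corollary~\ref{cor:positivity}.

\subsection{Proof of Theorem~\ref{thm:main}}
Let $s$ be the least power of $\ell$ with $s^r\geq n+2$, and let $q$ be the least power of $p$ greater than $6ps$.
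Then
\[
s<\ell\,(n+2)^{1/r},\qquad 6ps\leq d<6p^2s.
\]
Choose $e$ as in \S\ref{ss:degree}.
Proposition~\ref{prop:pointless} gives a variety $X$ of dimension $n$ satisfying (i)--(iii).
The assumption on $n$ implies that $n\geq r$ and $(n+2)^{1/r}\geq2(6p^3\ell)^{r-1}$.
Hence
\[
2(pd)^{r-1}<2(6p^3\ell)^{r-1}(n+2)^{(r-1)/r}\leq n+2.
\]
By Corollary~\ref{cor:positivity}, $X$ is $r$-Fano.\qed

\section{Fano varieties with negative second Chern class}\label{sec:chern}

\subsection{}
The coefficient $a_1$ in \eqref{eq:aj} grows with $n$, whereas the lower bound $a_2>\frac34d^2$ does not depend on $n$.
We can therefore lower the dimension until $a_1=1$ and still keep $a_2$ large.

\subsection{Proof of Theorem~\ref{thm:chern}}
Choose $q$ with $d=q-1\geq72p^3\ell^2$.
Let $s$ be the largest power of $\ell$ with $6ps\leq d$, choose $e$ as in \S\ref{ss:degree}, and set
\[
n=e+(p-1)d-1.
\]
Since $s>d/(6p\ell)$, we have
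\[
6\leq n+2\leq\bigl(2p-\tfrac32\bigr)d+1\leq2pd\leq\frac{d^2}{36p^2\ell^2}<s^2.
\]
Thus Proposition~\ref{prop:pointless} applies with $r=2$.
For the resulting variety, \eqref{eq:aj} gives $a_1=1$, and Corollary~\ref{cor:positivity} gives $a_2>\frac34d^2$.
Hence $X$ is $2$-Fano, and
\[
\ch_2(T_X)=\mu\,c_1(T_X)^2,\qquad
c_2(T_X)=\bigl(\tfrac12-\mu\bigr)c_1(T_X)^2,
\]
where $\mu=a_2/2>\frac38d^2$.
It remains to take $q$ sufficiently large.\qed

\begin{remark}\label{rem:sixteen}
The bounds above are far from optimal.
The values
\[
p=2,\qquad q=8,\qquad \ell=s=5,\qquad e=10,\qquad n=16
\]
satisfy the hypotheses of Proposition~\ref{prop:pointless} with $r=2$, and give $a_1=1$ and $a_2=65$.
Over $\FF_2(t)$, and over $\overline{\FF}_2(t_1,t_2)$, we obtain a smooth Fano variety of dimension $16$ and Picard number one with
\[
\ch_2=\tfrac{65}{2}\,c_1^2,\qquad c_2=-32\,c_1^2.
\]
Its elementary obstruction vanishes, and all its closed points have degree divisible by $5$.
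\end{remark}

\begin{remark}\label{rem:limits}
The construction has three limitations.

First, it cannot treat odd $r$.
If $r$ is odd and $a_r>0$, then \eqref{eq:aj} gives $N+1>e^r$.
By the Tsen--Lang theorem, $H_f$ then has a rational point over a function field of dimension $r$, and so does $X_f$.
In particular, we obtain no counterexample over function fields of curves over an algebraically closed field.

Second, like the fourfold of \cite{WW} and for the same reason, our varieties contain no free rational curve.
Over $\overline K$, the map $L^{pd}|_X\to\Omega_X$ induced by $\beta$ vanishes only at the images of the finitely many singular points of $H_f$.
For every nonconstant $\varphi:\PP^1\to X_{\overline K}$, the bundle $\varphi^*\Omega_X$ therefore contains a line bundle of positive degree.
Thus $X$ is not separably rationally connected.

Third, the examples of Theorem~\ref{thm:chern} with $\mu>\frac12$ do not lift to characteristic zero, since they violate the inequality $c_2\cdot c_1^{n-2}\geq0$ recalled in the introduction.
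The problem over the complex numbers is not addressed by our results.
\end{remark}

\begin{thebibliography}{dJHS11}

\bibitem[ABC+22]{ABC}
C.~Araujo, R.~Beheshti, A.-M.~Castravet, K.~Jabbusch, S.~Makarova, E.~Mazzon, L.~Taylor, and N.~Viswanathan,
\emph{Higher Fano manifolds},
Rev. Un. Mat. Argentina \textbf{64} (2022).

\bibitem[AC12]{AC12}
C.~Araujo and A.-M.~Castravet,
\emph{Polarized minimal families of rational curves and higher Fano manifolds},
Amer. J. Math. \textbf{134} (2012).

\bibitem[AC13]{AC13}
C.~Araujo and A.-M.~Castravet,
\emph{Classification of $2$-Fano manifolds with high index},
in: A Celebration of Algebraic Geometry, Clay Math. Proc. \textbf{18}, 2013.

\bibitem[CTS87]{CTS}
J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc,
\emph{La descente sur les vari\'et\'es rationnelles, II},
Duke Math. J. \textbf{54} (1987).

\bibitem[dJHS11]{dJHS}
A.~J.~de Jong, X.~He, and J.~Starr,
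\emph{Families of rationally simply connected varieties over surfaces and torsors for semisimple groups},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{114} (2011).

\bibitem[dJS03]{dJS03}
A.~J.~de Jong and J.~Starr,
\emph{Every rationally connected variety over the function field of a curve has a rational point},
Amer. J. Math. \textbf{125} (2003).

\bibitem[dJS06]{dJS06}
A.~J.~de Jong and J.~Starr,
\emph{A note on Fano manifolds whose second Chern character is positive},
preprint, 2006.

\bibitem[dJS07]{dJS07}
A.~J.~de Jong and J.~Starr,
\emph{Higher Fano manifolds and rational surfaces},
Duke Math. J. \textbf{139} (2007).

\bibitem[Eke87]{Ekedahl}
T.~Ekedahl,
\emph{Foliations and inseparable morphisms},
in: Algebraic Geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part~2, 1987.

\bibitem[Esn03]{Esnault}
H.~Esnault,
\emph{Varieties over a finite field with trivial Chow group of $0$-cycles have a rational point},
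Invent. Math. \textbf{151} (2003).

\bibitem[Fos73]{Fossum}
R.~M.~Fossum,
\emph{The Divisor Class Group of a Krull Domain},
Springer, 1973.

\bibitem[GHS03]{GHS}
T.~Graber, J.~Harris, and J.~Starr,
\emph{Families of rationally connected varieties},
J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[Hir99]{Hirokado}
M.~Hirokado,
\emph{A non-liftable Calabi--Yau threefold in characteristic $3$},
Tohoku Math. J. \textbf{51} (1999).

\bibitem[Lan52]{Lang}
S.~Lang,
\emph{On quasi algebraic closure},
Ann. of Math. \textbf{55} (1952).

\bibitem[Miy87]{Miyaoka}
Y.~Miyaoka,
\emph{The Chern classes and Kodaira dimension of a minimal variety},
in: Algebraic Geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10}, 1987.

\bibitem[Nag57]{Nagata}
M.~Nagata,
\emph{Note on a paper of Lang concerning quasi algebraic closure},
Mem. Coll. Sci. Univ. Kyoto Ser. A Math. \textbf{30} (1957).

\bibitem[Ou23]{Ou}
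W.~Ou,
\emph{On generic nefness of tangent sheaves},
Math. Z. \textbf{304} (2023).

\bibitem[SGA2]{SGA2}
A.~Grothendieck,
\emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux},
North-Holland, 1968.

\bibitem[SX17]{SX}
J.~Starr and C.~Xu,
\emph{Rational points of rationally simply connected varieties over global function fields},
preprint, 2017.

\bibitem[WW26]{WW}
J.~Waldron and J.~Witaszek,
\emph{An irregular smooth Fano fourfold in positive characteristic},
arXiv:2609.29924, 2026.

\end{thebibliography}

\end{document}
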